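\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\inr}[1]{\langle #1\rangle}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\smin}{s_{\min}}
\newcommand{\IND}{\mathbf{1}}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\pf}{\noindent{\bf Proof.}\ \ }
\newcommand{\epf}{\mbox{}\nolinebreak\hfill\rule{2mm}{2mm}\par\medbreak}

\begin{document}
\title{Invertibility of square random matrices\\ under weak moment assumptions}
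\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that the smallest singular value of an $n\times n$ matrix with independent, non-degenerate entries is at least of the Gaussian order $n^{-1/2}$ as soon as the entries have a bounded moment of some order $\alpha>2/3$. The exponent $2/3$ cannot be lowered, even for iid entries whose law does not depend on $n$. For $\alpha<2/3$ the worst-case order is $n^{1-1/\alpha+o(1)}$, and without moments there is no lower bound at all. We also identify the critical moment, which is $1$, for the shift-independent estimate of Sankar, Spielman and Teng when the noise has bounded densities.
\end{abstract}

\section{Introduction and main results}

Many questions in numerical analysis, convex geometry and spectral theory depend on how far a square matrix is from being singular. That distance is the smallest singular value,
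$$
\smin(A)=\inf_{\|x\|_2=1}\|Ax\|_2 .
$$
For an $n\times n$ standard Gaussian matrix it is typically of order $n^{-1/2}$ \cite{Ed}, and much of the non-asymptotic theory of random matrices has grown out of the attempt to find which properties of the entries are responsible for this. The survey \cite{TikICM} describes the subject and its applications.

Some non-degeneracy is clearly required. It is usually expressed through the concentration function $\cL(\xi,r)=\sup_{b\in\R}P(|\xi-b|\le r)$.

\begin{Definition}
A real random variable $\xi$ satisfies the \textbf{small-ball condition} with constants $u>0$ and $0<\beta<1$ if $\cL(\xi,u)\le 1-\beta$.
\end{Definition}

Every non-constant random variable satisfies this condition for some $u$ and $\beta$. Rudelson and Vershynin \cite{RV08} proved that if the entries of $A$ are iid, centred, of variance one and subgaussian, then
\begin{equation}\label{eq:RV}
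P\big(\smin(A)\le \eps n^{-1/2}\big)\le C\eps+Ce^{-cn},\qquad \eps\ge0 .
\end{equation}
Rebrova and Tikhomirov \cite{RT} removed the subgaussian assumption. Following work of Livshyts \cite{Liv}, Livshyts, Tikhomirov and Vershynin \cite{LTV} obtained \eqref{eq:RV} for independent entries that satisfy a small-ball condition and $\E\|A\|_{\HS}^2\le Cn^2$.

All of these results use second moments, and less is known below that level. There are polynomial lower bounds that lose a power of $\|A\|$ (see the appendix of \cite{BC}), a bound of order $1/n$ for entries with bounded densities (see \cite{TikShift}), and precise results for entries of stable type \cite{Lou}. For tall matrices, on the other hand, moments are irrelevant: a small-ball condition alone gives the Gaussian lower bound \cite{LM,TikRect}. This raises the question of whether moments are needed for the bound $n^{-1/2}$ in the square case and, if so, how many.

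Lecu\'e and Mendelson \cite{LM} answered the corresponding question for sparse recovery. They derived every lower estimate from a small-ball condition, and used moments only for an upper estimate on individual columns. They then showed that this one use is unavoidable, by adding rare large spikes to a bounded variable. We follow the same plan for the invertibility problem.

\medskip
\noindent{\bf Theorem A.} \textit{Let $0<\alpha\le1$ and $\kappa,\gamma>0$. Let $A$ be an $n\times n$ matrix whose entries are independent, satisfy the small-ball condition with constants $u$ and $\beta$, and have $\E|a_{ij}|^\alpha\le\kappa$. Then for every $t\ge0$,
$$
P\big(\smin(A)\le t\big)\le Ct\big(\sqrt n+n^{1/\alpha-1+\gamma}\big)+Cn^{-c},
$$
where $C,c>0$ depend only on $\alpha,\kappa,\gamma,u,\beta$. In particular, if $\alpha>2/3$ then
$$
P\big(\smin(A)\le \eps n^{-1/2}\big)\le C\eps+Cn^{-c},\qquad \eps\ge0 .
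$$}

The entries need not be identically distributed, have a density, or have a mean. The main ingredient of the proof is a statement in which moments serve only to guarantee tightness, and which therefore allows an arbitrary shift. It says that if the inverse is much larger than in the Gaussian case, then a single entry of the inverse is to blame.

\medskip
\noindent{\bf Theorem B.} \textit{Let $\alpha,\kappa>0$ and $A=M+Z$, where $M$ is any deterministic $n\times n$ matrix. Assume that the entries of $Z$ are independent and atomless, satisfy the small-ball condition with constants $u$ and $\beta$, and have $\E|z_{ij}|^\alpha\le\kappa$. If $n\ge n_0$, $L$ is an integer with $\log^2n\le L\le n^{1/4}$ and $t>0$, then
$$
P\Big(\|A^{-1}\|_{\HS}\ge \frac1t,\ \ \max_{i,j}|(A^{-1})_{ij}|<\frac{\|A^{-1}\|_{\HS}}{L^{3}}\Big)
\le Ct\sqrt n+\frac{C\log^2n}{\sqrt L}.
$$
Here $C$ and $n_0$ depend only on $\alpha,\kappa,u,\beta$. If the entries have densities bounded by $D$, the last term may be omitted, with constants that also depend on $D$.}
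\medskip

One might expect heavy tails to make $\smin$ larger, and the restriction $\alpha>2/3$ to come from the proof. Our next result shows that the restriction is necessary. We say that $A_n$ is \emph{generated by} $\xi$ if it is an $n\times n$ matrix of independent copies of $\xi$.

\medskip
\noindent{\bf Theorem C.} \textit{There is an absolute constant $c>0$ with the following properties.
\begin{enumerate}
\item For every $0<\alpha<2/3$ there is a symmetric, non-constant $\xi$ with $\E|\xi|^\alpha<\infty$ such that the matrices generated by $\xi$ satisfy, for every $\gamma>0$,
$$
\limsup_{n\to\infty}P\big(\smin(A_n)\le n^{1-1/\alpha+\gamma}\big)\ge c .
$$
\item For every sequence $t_n>0$ there is a symmetric, non-constant $\xi$ for which $\limsup_{n}P(\smin(A_n)\le t_n)\ge c$.
\end{enumerate}}

Together, Theorems A and C determine the best exponent that a moment of order $\alpha$ guarantees with probability tending to one:
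$$
\smin(A)\ \ge\ n^{-\max\{1/2,\ 1/\alpha-1\}-o(1)} .
$$

The source of the exponent can be seen in the example. Add spikes of size $R$, with probability $(\log n)/n$, to a bounded variable that has an atom at $0$. With constant probability, exactly one row and one column receive no spike, and the entry at their intersection vanishes. The corresponding Schur complement is then at most $n^{1+o(1)}/R$. A moment of order $\alpha$ permits $R=n^{1/\alpha-o(1)}$, and $n/R$ falls below $n^{-1/2}$ when $\alpha<2/3$. This combines the spiky variables of \cite{LM} with the examples of Rudelson and of Tao and Vu \cite{TV,JSS}, in which the large part of the matrix is a deterministic shift.

\begin{Remark}
The additive term in Theorem A is polynomially small, so for very small $\eps$ the estimate \eqref{eq:RV} remains stronger where it applies. At $\alpha=2/3$ we obtain $n^{-1/2-o(1)}$, and we do not decide whether the $o(1)$ can be removed.
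\end{Remark}

Theorems A and B are proved in Section~\ref{sec:AB}, and Theorem C in Section~\ref{sec:C}. Section~\ref{sec:smooth} concerns smoothed analysis. We show there that noise with bounded densities and a moment of order greater than $1$ satisfies the Gaussian estimate for every shift, and that this fails for every order below $1$.

We write $C,c,C_1,c_1$ for positive constants that may change from line to line and depend only on the parameters in the hypotheses. They never depend on $n$, $L$, $t$ or $M$. The singular values of a matrix $G$ are $s_1(G)\ge s_2(G)\ge\cdots$, its operator norm is $\|G\|$, and its pseudo-inverse is $G^+$. The non-increasing rearrangement of $(|x_j|)$ is $(x_j^*)$, and $\Sigma_s$ is the set of vectors with at most $s$ nonzero coordinates. Finally, set
$$
\|x\|_{[L]}=\Big(\sum_{j>L}(x_j^*)^2\Big)^{1/2},\qquad
\|G\|_{(k)}=\Big(\sum_{j>k}s_j(G)^2\Big)^{1/2}.
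$$
Thus $\|G\|_{(k)}$ is the Hilbert--Schmidt distance from $G$ to the matrices of rank at most $k$.

\section{Proof of Theorem A and Theorem B}\label{sec:AB}

Throughout this section $A=M+Z$ is as in Theorem B, so almost surely all its square submatrices are invertible. We speak of the \emph{smooth case} when the densities are bounded by $D$. Put $\omega_L=0$ in the smooth case and $\omega_L=L^{-1/2}$ otherwise.

We need three classical facts about independent real random variables $\xi_j$.
\begin{description}
\item[(F1)] (Kolmogorov--Rogozin \cite{Rog}.) If $0<r_j\le r$, then
$$
\cL\Big(\sum_j\xi_j,r\Big)\le Cr\Big(\sum_j r_j^2\big(1-\cL(\xi_j,r_j)\big)\Big)^{-1/2}.
$$
\item[(F2)] (Rogozin and Ball; see \cite[Theorem 1.2]{RVimages}.) If the $\xi_j$ have densities bounded by $D$, then $\sum_jv_j\xi_j$ has a density bounded by $\sqrt2D/\|v\|_2$.
\item[(F3)] (Talagrand \cite{Tal}.) If $|\xi_j|\le r$ and $f\ge0$ is convex and $1$-Lipschitz, then
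$P\big(|f(\xi)-\|f(\xi)\|_{L_2}|\ge s\big)\le C\exp(-cs^2/r^2)$.
\end{description}

We begin with estimates for a single row or column. Let $X=(m_j+z_j)_j$, where the $m_j$ are deterministic and the $z_j$ are independent and satisfy the assumptions on the entries of $Z$. Fix $r_0$ with $\kappa r_0^{-\alpha}\le\beta/2$. Let $\mu_j$ be the law of $z_j$ conditioned on $|z_j|\le r_0$, and let $\bar z_j$ be its mean. Then
$$
\cL(\mu_j,u)\le\frac{1-\beta}{1-\beta/2}\le1-\frac\beta2,
$$
so the variance of $\mu_j$ lies between $u^2\beta/2$ and $r_0^2$. The law of $z_j$ can be written as $(\mu_j+\mu_j')/2$ for a probability measure $\mu_j'$. In the smooth case both measures have densities bounded by $2D$.

Set $\theta=u\sqrt\beta/16$ and $\delta=\min\{1/4,\theta^2/(8r_0^2)\}$, and generate $X$ in two stages. First place each index, independently, in $J_1$ with probability $\delta$, in $J_2$ with probability $1/2-\delta$, and in neither set otherwise. We call $(J_1,J_2)$ the \emph{labels}. Then draw the $z_j$ independently, from $\mu_j$ if $j\in J_1\cup J_2$ and from $\mu_j'$ otherwise. Put
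$$
U_l=\sum_{j\in J_l}(z_j-\bar z_j)e_j,\qquad l=1,2 .
$$
Given the labels, $U_1$, $U_2$ and $X-U_1-U_2$ are independent, and the first two are centred. Let $P'$ and $\E'$ denote probability and expectation given the labels.

We shall use Chernoff's inequality in the following form. If weights in $[0,1]$ have sum $w$, and each is retained independently with probability $q$, then the retained weight lies in $[qw/2,2qw]$ with probability at least $1-2e^{-qw/8}$.

\begin{Lemma}\label{lem:norm}
Let $T$ be a matrix with $\|T\|\le1$ and $\|T\|_{\HS}^2=h>0$. Outside a set of labels of probability at most $Ce^{-ch}$, one has $\E'\|TU_1\|_2^2\le\theta^2h$,
$$
P'\big(\|TU_1\|_2>\theta\sqrt h\big)\le Ce^{-ch}\quad\text{and}\quad
\sup_yP'\big(\|y+TU_2\|_2\le2\theta\sqrt h\big)\le Ce^{-ch}.
$$
Consequently, for every matrix $G$ and every integer $k\ge1$,
\begin{equation}\label{eq:sb}
P\big(\|GX\|_2<2\theta\|G\|_{(k)}\big)\le Ce^{-ck}.
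\end{equation}
\end{Lemma}

\pf By Chernoff's inequality we may assume that $\sum_{J_1}\|Te_j\|_2^2\le2\delta h$ and $\sum_{J_2}\|Te_j\|_2^2\ge h/8$. Then
$$
\E'\|TU_1\|_2^2\le2\delta r_0^2h\le\theta^2h/4,\qquad
\E'\|y+TU_2\|_2^2\ge u^2\beta h/16=16\theta^2h,
$$
and (F3) gives the two probability estimates.

For \eqref{eq:sb} we may assume that $s=s_k(G)>0$. Let $T$ have the singular vectors of $G$ and the singular values $\min\{s_j(G)/s,1\}$. Then $h\ge k$, $s\sqrt h\ge\|G\|_{(k)}$ and $\|GX\|_2\ge s\|TX\|_2$. Apply the last estimate with $y=T(X-U_2)$.
\epf

\begin{Lemma}\label{lem:linear}
Let $L\ge1$ be an integer and let $\|v\|_{[L]}>0$. Outside a set of labels of probability at most $Ce^{-cL}$, one has, conditionally on the labels,
$$
\cL\big(\inr{U_l,v},\eps\big)\le C\Big(\frac{\eps}{\|v\|_{[L]}}+\omega_L\Big)\qquad\text{for } l=1,2 \text{ and every }\eps>0 .
$$
\end{Lemma}

\pf Put $w_j=\min\{|v_j|,v_L^*\}$, so that $\|w\|_2\ge\max\{\sqrt L\,v_L^*,\|v\|_{[L]}\}$. By Chernoff's inequality for the weights $(w_j/v_L^*)^2$, we may assume that $\sum_{J_l}w_j^2\ge\delta\|w\|_2^2/2$ for $l=1,2$. In the smooth case apply (F2). In general, apply (F1) to the nonzero summands, with $r_j=uw_j$ and $r=\max\{\eps,uv_L^*\}$. This gives the bound $C(\eps+v_L^*)/\|w\|_2$.
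\epf

The next lemma says that this small-ball estimate survives when the law of $X$ is reweighted by the reciprocal of a quadratic function of large effective rank.

\begin{Lemma}\label{lem:key}
Let $T,h,v,L$ be as above, let $\lambda\ge0$ and set $Q(x)=1+\lambda\|Tx\|_2^2$. For $b\in\R$ and $\eps>0$, put $\cE=\{|\inr{X,v}-b|\le\eps\}$ and $\psi=\eps/\|v\|_{[L]}+\omega_L$. Then for every $q>0$,
$$
\E\Big[\min\Big\{q,\frac1{Q(X)}\Big\}\IND_{\cE}\Big]\le C\psi\Big(\E\frac1{Q(X)}+qe^{-c\min\{h,L\}}\Big).
$$
\end{Lemma}

\pf Consider the probability that $\cE$ occurs and the labels are exceptional for Lemma~\ref{lem:linear}. In the smooth case it is at most $C\psi e^{-cL}$, by (F2) applied conditionally on the labels. Otherwise it is at most $Ce^{-cL}\le C\omega_Le^{-cL/2}$. For all other labels $P'(\cE)\le C\psi$, so those among them that are exceptional for Lemma~\ref{lem:norm} contribute at most $C\psi e^{-ch}$ to $P(\cE)$. Since the integrand is at most $q$, it remains to treat labels that are not exceptional for either lemma.

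Fix such labels, put $Y=X-U_1$, and let
$$
\cB_1=\{\|TU_1\|_2>\theta\sqrt h\},\qquad \cB_2=\{\|TY\|_2\le2\theta\sqrt h\}.
$$
Both events have conditional probability at most $Ce^{-ch}$. The first does not involve $U_2$ and the second does not involve $U_1$. Applying Lemma~\ref{lem:linear} to the vector that is not involved, we get
$$
P'\big(\cE\cap(\cB_1\cup\cB_2)\big)\le C\psi e^{-ch}.
$$

Outside $\cB_1\cup\cB_2$ one has $\|TX\|_2\ge\|TY\|_2/2$, and so $Q(X)\ge Q(Y)/4$. Outside $\cB_2$,
$$
\E'[Q(X)\,|\,Y]=Q(Y)+\lambda\E'\|TU_1\|_2^2\le2Q(Y).
$$
By Jensen's inequality, $1/Q(X)\le8\,\E'[1/Q(X)\,|\,Y]$ outside $\cB_1\cup\cB_2$. The right-hand side is a function of $Y$, and $P'(\cE\,|\,Y)\le C\psi$. Hence
$$
\E'\big[Q(X)^{-1}\IND_{\cE\setminus(\cB_1\cup\cB_2)}\big]\le C\psi\,\E'Q(X)^{-1}.
$$
Integrating over the labels completes the proof.
\epf

We now turn to the matrix. Let $W=A^{-1}$, let $X_i$ be the $i$-th row of $A$, and let $B_i$ be $A$ with that row deleted. Set
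$$
\nu_i=\frac{We_i}{\|We_i\|_2},\qquad d_i=|\inr{X_i,\nu_i}|=\frac1{\|We_i\|_2},\qquad p_i=\frac{\|We_i\|_2^2}{\|W\|_{\HS}^2}.
$$
The vector $\nu_i$ spans the kernel of $B_i$, so up to an irrelevant sign it is a function of $B_i$.

Reducing invertibility to the distances $d_i$ goes back to \cite{RV08}, and a version without nets, based on $\|W\|_{\HS}$, appears in \cite{TikShift}. A union bound over $i$ is too costly for our purposes. Instead we select one row according to the weights $p_i$. These weights depend on the selected row, and to handle that dependence we compare them with the marginals of volume sampling \cite{DRVW}.

Let $\sigma_r$ denote the $r$-th elementary symmetric polynomial. For a matrix it is evaluated at the eigenvalues, and equals the sum of the principal $r\times r$ minors. For $1\le k\le n-1$ put
$$
p_{i,k}=\frac{\sigma_{n-k}(B_iB_i^\top)}{\sigma_{n-k}(AA^\top)} .
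$$

\begin{Lemma}\label{lem:weights}
One has $\sum_ip_{i,k}=k$ and $p_i\le p_{i,k}$. Moreover,
$$
1/p_{i,k}=1+\lambda\|TX_i\|_2^2,
$$
where $\lambda$ and $T$ depend only on $B_i$ and $k$, and satisfy
$$
\|T\|\le1,\qquad\|T\|_{\HS}^2=k+1,\qquad0<\lambda\le\|B_i^+\|_{(k-1)}^2 .
$$
\end{Lemma}

\pf Let $r=n-k$. A principal $r\times r$ minor of $AA^\top$ avoids exactly $k$ indices, which gives the first identity. Cramer's rule for $(AA^\top)^{-1}=W^\top W$ gives $p_{i,1}=p_i$.

Let $a=(a_1,\dots,a_n)$ be the eigenvalues of $B_i^\top B_i$, exactly one of which is zero, and let $v_1,\dots,v_n$ be corresponding orthonormal eigenvectors. Write $a^{(l)}$ for $a$ with $a_l$ omitted. Since $A^\top A=B_i^\top B_i+X_iX_i^\top$,
$$
\det(sI+A^\top A)=\prod_l(s+a_l)+\sum_l\inr{X_i,v_l}^2\prod_{j\ne l}(s+a_j).
$$
Comparing the coefficients of $s^k$,
$$
\frac1{p_{i,k}}=1+\sum_l\frac{\sigma_{r-1}(a^{(l)})}{\sigma_r(a)}\inr{X_i,v_l}^2 .
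$$
The reciprocal of the $l$-th coefficient is $a_l+\sigma_r(a^{(l)})/\sigma_{r-1}(a^{(l)})$, which is non-increasing in $r$ by Newton's inequalities. Thus $p_{i,k}$ is non-decreasing in $k$.

Take $\lambda=\sigma_{r-1}(a)/\sigma_r(a)$ and define $T$ by $Tv_l=\big(\sigma_{r-1}(a^{(l)})/\sigma_{r-1}(a)\big)^{1/2}v_l$. Then $\|T\|\le1$ and $\|T\|_{\HS}^2=n-(r-1)=k+1$. Finally, let $b_1\ge\dots\ge b_{n-1}$ be the reciprocals of the nonzero $a_l$. Then
$$
\lambda=\frac{\sigma_k(b)}{\sigma_{k-1}(b)}\le\sum_{l\ge k}b_l=\|B_i^+\|_{(k-1)}^2,
$$
because every set of $k$ indices contains one that is at least $k$.
\epf

\begin{Corollary}\label{cor:select}
Let $n\ge n_0$, $L\ge\log^2n$, $1\le K\le2n$ and $\eps,\tau>0$. Then
$$
\sum_{i=1}^n\E\Big[\min\Big\{p_i,\frac Kn\Big\}\IND_{\{d_i\le\eps,\ \|\nu_i\|_{[L]}\ge\tau\}}\Big]\le C\Big(\frac\eps\tau+\omega_L\Big)\log(2K).
$$
\end{Corollary}

\pf Take $k=\lceil C_1\log(2K)\rceil$, which is at most $\min\{L,n-1\}$ for large $n$. Replace $p_i$ by $p_{i,k}$, condition on $B_i$, and apply Lemma~\ref{lem:key} with $q=K/n$. Since $\sum_ip_{i,k}=k$, the sum is at most $C(\eps/\tau+\omega_L)(k+Ke^{-ck})$. For a suitable $C_1$ one has $Ke^{-ck}\le1$.
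\epf

Corollary~\ref{cor:select} requires a lower bound on the distance from $\nu_i$ to the sparse vectors. Under our assumptions that distance may really be small, as it is in the example behind Theorem C. It can nevertheless be estimated without an upper bound on $\|A\|$, by a small-ball estimate and a union bound over supports, in the spirit of \cite[Corollary 2.5]{LM}.

\begin{Lemma}\label{lem:normal}
Let $n\ge n_0$ and $\log^2n\le L\le n^{1/4}$. The event
$$
\cN_{i,L}=\Big\{\|\nu_i\|_{[L]}\ge2\theta\|\nu_i\|_\infty\|B_i^+\|_{(L^2-1)}\Big\}
$$
depends only on $B_i$ and has probability at least $1-e^{-L}$. On this event,
\begin{equation}\label{eq:normal}
\|\nu_i\|_{[L]}\ge2\theta\|\nu_i\|_\infty\|W\|_{(L^2)} .
\end{equation}
\end{Lemma}

\pf Write $B=B_i$ and $\nu=\nu_i$. Fix a set $J$ of $L$ indices and some $j\in J$. Let $y$ be the $j$-th column of $B$, and let $G$ be the inverse of the matrix formed by the other columns. Since $B\nu=0$,
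$$
(\nu(l))_{l\notin J}=-\nu(j)\,G'y,
$$
where $G'$ is obtained from $G$ by deleting $L-1$ rows.

Deleting a column of $B$ does not increase its singular values. Together with interlacing, this gives $s_l(G')\ge s_{l+L-1}(G)\ge s_{l+L-1}(B^+)$, and hence $\|G'\|_{(L^2-L)}\ge\|B^+\|_{(L^2-1)}$. The column $y$ is independent of $G'$. By \eqref{eq:sb} and the union bound,
$$
\|(\nu(l))_{l\notin J}\|_2\ge2\theta|\nu(j)|\,\|B^+\|_{(L^2-1)}
$$
holds for all pairs $(J,j)$, except with probability $CLn^Le^{-c(L^2-L)}\le e^{-L}$. Let $J$ index the $L$ largest coordinates of $\nu$ and let $j$ index the largest one. This proves the first claim.

The second follows from $s_l(B)\le s_l(A)$, which gives
$$
\|B^+\|_{(k-1)}^2=\sum_{l\le n-k}s_l(B)^{-2}\ge\sum_{l\le n-k}s_l(A)^{-2}=\|W\|_{(k)}^2 .
$$
\epf

\noindent{\bf Proof of Theorem B.} We may assume that $t\le n^{-1/2}$. Put $H=\|W\|_{\HS}$ and work on the event $H\ge1/t$, where
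\begin{equation}\label{eq:dp}
d_i=\frac1{H\sqrt{p_i}}\le\frac t{\sqrt{p_i}} .
\end{equation}
Call a nonzero vector $x$ \emph{spread} if $\|x\|_{[L]}\ge\|x\|_2/10$, and \emph{localized} otherwise.

Suppose first that the spread columns of $W$ carry at least one tenth of $H^2$, that is, their weights $p_i$ sum to at least $1/10$. Those with $p_i>1/(20n)$ then have total weight at least $1/20$. For such an index, let $l\ge0$ be the least integer with $p_i\le2^l/n$. Then $2^l\le2n$ and $p_i\ge2^l/(20n)$. By \eqref{eq:dp},
$$
\frac1{20}\le\sum_{1\le2^l\le2n}\ \sum_{i=1}^n\min\Big\{p_i,\frac{2^l}n\Big\}\IND_{\{d_i\le t\sqrt{20n}\,2^{-l/2},\ \|\nu_i\|_{[L]}\ge1/10\}} .
$$
By Corollary~\ref{cor:select} and Markov's inequality, this has probability at most
$$
C\sum_{1\le2^l\le2n}(l+1)\big(t\sqrt n\,2^{-l/2}+\omega_L\big)\le C\big(t\sqrt n+\omega_L\log^2n\big).
$$
The same argument, applied to $A^\top$, covers the case in which the spread rows of $W$ carry at least one tenth of $H^2$.

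We also discard the event that, for some $i$, $\cN_{i,L}$ fails and $d_i\le2t\sqrt n$. Its probability is at most $ne^{-L}\le L^{-1/2}$. In the smooth case, conditioning on $B_i$ and using (F2) bounds it by $Cne^{-L}t\sqrt n\le Ct\sqrt n$.

We claim that in the remaining case $W$ has a large entry. Mark the $L$ largest entries of every localized column of $W$, and also those of every localized row. Each marking covers at least $0.9\cdot0.99$ of $H^2$. Let $V$ be the matrix that retains the entries marked twice and is zero elsewhere. Then $\|V\|_{\HS}^2\ge3H^2/4$.

Among the localized columns, let $i$ maximize $p_i$. Every column of $V$ has norm at most $\sqrt{p_i}H$, and every row of $V$ has at most $L$ nonzero entries. The Cauchy--Schwarz inequality in each row gives $\|V\|\le\sqrt{Lp_i}\,H$.

Since $p_i\ge0.9/n$, \eqref{eq:dp} gives $d_i\le2t\sqrt n$, so $\cN_{i,L}$ holds. Since $\nu_i$ is localized, $\|\nu_i\|_\infty\ge1/(2\sqrt L)$. By \eqref{eq:normal}, for large $n$,
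$$
\|W\|_{(L^2)}\le\sqrt L/\theta\le\sqrt n/4\le H/4 .
$$
The singular value decomposition therefore gives $W=W'+W''$, where $W'$ has nuclear norm at most $LH$ and $\|W''\|_{\HS}\le H/4$. Hence
$$
\frac34H^2\le\|V\|_{\HS}^2=\mathrm{tr}(V^\top W)\le LH\|V\|+\frac{H^2}4\le L^{3/2}\sqrt{p_i}\,H^2+\frac{H^2}4 .
$$
Thus $\sqrt{p_i}\ge1/(2L^{3/2})$, and the largest entry of $We_i$ has absolute value $\sqrt{p_i}H\|\nu_i\|_\infty\ge H/(4L^2)\ge H/L^3$.
\epf

So far the value of $\alpha$ has affected only the constants. It enters Theorem A through the following lemma, which rests on an upper estimate for a few columns at a time. The use of biorthogonality is borrowed from the upper bound on $\smin$ in \cite{RVupper}.

\begin{Lemma}\label{lem:moment}
If $M=0$, $\alpha\le1$ and $1\le k\le n-1$, then $\E\|W\|_{(k)}^{-\alpha}\le2\kappa(k+1)^2n^{1-\alpha}$.
\end{Lemma}

\pf Put $m=k+1$ and choose $N\ge n/(2m)$ disjoint sets $J$, each of $m$ indices. Let $A_J$ consist of the columns of $A$ in $J$, and $W_J$ of the rows of $W$ in $J$. Let $\Pi_J$ be the orthogonal projection onto the orthogonal complement of the other columns of $A$. It has rank $m$ and is independent of $A_J$.

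From $WA=I$ we get $W_J\Pi_JA_J=W_JA_J=I_m$, and so $s_m(W_J)\ge\|\Pi_JA_J\|^{-1}$. An approximation of $W$ of rank at most $k$ restricts to one of each $W_J$. Therefore
$$
\|W\|_{(k)}^2\ge\sum_J\|W_J\|_{(k)}^2\ge\sum_J\|\Pi_JA_J\|^{-2}.
$$
Next, $\|\Pi_JA_J\|\le\sum_{j\in J}\sum_l|a_{lj}|\,\|\Pi_Je_l\|_2$ and $\sum_l\|\Pi_Je_l\|_2^2=m$. By subadditivity of $x^\alpha$, independence and H\"older's inequality,
$$
\E\|\Pi_JA_J\|^\alpha\le\kappa m\,\E\sum_l\|\Pi_Je_l\|_2^\alpha\le\kappa m^{1+\alpha/2}n^{1-\alpha/2}.
$$
By convexity of $x^{-\alpha/2}$, $\|W\|_{(k)}^{-\alpha}\le N^{-1-\alpha/2}\sum_J\|\Pi_JA_J\|^\alpha$. Taking expectations proves the claim.
\epf

\noindent{\bf Proof of Theorem A.} Add to each entry an independent variable that is uniform on $[-\zeta,\zeta]$, where $\zeta\le1$. This preserves the small-ball condition, increases $\kappa$ by at most $1$, and changes $\smin$ by at most $\zeta n$. Letting $\zeta\to0$, we see that it suffices to treat atomless entries and $t>0$. We may also assume that $\gamma\le1$ and that $n$ is large.

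Let $L=\lceil n^{\alpha\gamma/70}\rceil$. If $\smin(A)\le t$ then $\|W\|_{\HS}\ge1/t$. If in addition the $i$-th column of $W$ has an entry of absolute value at least $L^{-3}\|W\|_{\HS}$, then the event
\begin{equation}\label{eq:Pi}
\cP_i=\big\{p_i\ge L^{-6},\ \ \|\nu_i\|_\infty\ge L^{-3},\ \ d_i\le L^3t\big\}
\end{equation}
occurs. By Theorem B,
\begin{equation}\label{eq:reduction}
P\big(\smin(A)\le t\big)\le C\big(t\sqrt n+\omega_L\log^2n\big)+P\Big(\bigcup_i\cP_i\Big).
\end{equation}

Put $L_1=L^{14}$, which is at most $n^{1/4}$. By Lemma~\ref{lem:normal}, Lemma~\ref{lem:moment} and Markov's inequality, with probability at least $1-C/L$ all the events $\cN_{i,L_1}$ hold and
$$
\|W\|_{(L_1^2)}\ge L^{-57/\alpha}n^{1-1/\alpha}.
$$
In that case \eqref{eq:normal} shows that $\cP_i$ implies
$$
\|\nu_i\|_{[L_1]}\ge\tau:=2\theta L^{-60/\alpha}n^{1-1/\alpha}.
$$
Apply Corollary~\ref{cor:select} with $L_1$ in place of $L$ and with $K=n$. Since $p_i\ge L^{-6}$ on $\cP_i$,
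$$
P\Big(\bigcup_i\cP_i\Big)\le\frac CL+CL^6\Big(\frac{L^3t}\tau+L^{-7}\Big)\log n
\le Ct\,L^{70/\alpha}n^{1/\alpha-1}+\frac{C\log n}L .
$$
As $L^{70/\alpha}\le Cn^\gamma$, the first assertion follows from \eqref{eq:reduction}. For the second, take $\gamma=3/2-1/\alpha$.
\epf

\section{Proof of Theorem C}\label{sec:C}

We first isolate the mechanism that produces a small singular value. It is the Schur complement computation that underlies the examples in \cite{TV,JSS}.

\begin{Lemma}\label{lem:border}
There is an absolute constant $c_0>0$ with the following property. Let $F$ be a deterministic $n\times n$ matrix whose $i$-th row and $j$-th column vanish, and whose complementary submatrix $F'$ satisfies $\|(F')^{-1}\|_{\HS}\le h$. Let $Y$ have independent symmetric entries that are bounded by $b$. If $bh\sqrt n\le c_0$, then conditionally on $y_{ij}$, with probability at least $1/2$,
$$
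\smin(F+Y)\le|y_{ij}|+4b^2h .
$$
\end{Lemma}

\pf Let $Y'$ be the corresponding submatrix of $Y$. By the standard norm estimate for matrices with bounded centred entries, $\|Y'\|\le Cb\sqrt n\le1/(2h)$ with probability at least $3/4$. On this event $G=(F'+Y')^{-1}$ exists and $\|G\|_{\HS}\le2h$.

Let $x$ and $y$ be the $i$-th row and the $j$-th column of $Y$, with $y_{ij}$ omitted. Given $Y'$, one has $\E\inr{x,Gy}^2\le4b^4h^2$, so $|\inr{x,Gy}|\le4b^2h$ with probability at least $3/4$. Let $v$ have $j$-th coordinate $1$ and remaining coordinates $-Gy$. Then $\|v\|_2\ge1$ and $\|(F+Y)v\|_2=|y_{ij}-\inr{x,Gy}|$.
\epf

In our example $F$ is the random matrix of spikes, so we need to control the inverse of a sparse matrix at the density where empty rows disappear. Set $\Lambda=\log n$ and $p=\Lambda/n$. Let $\eta$ be a $\{0,1\}$-valued variable with mean $p$, and let $w$ be independent of $\eta$ and uniform on $[-2,-1]\cup[1,2]$. Let $S$ be the $n\times n$ matrix generated by $\eta w$. Below, $n^{o(1)}$ always denotes a deterministic sequence.

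\begin{Theorem}\label{thm:sparse}
For large $n$, with probability at least $1/10$, the matrix $S$ is invertible and $\|S^{-1}\|_{\HS}\le n^{1+o(1)}$.
\end{Theorem}

Basak and Rudelson \cite{BR} proved the corresponding bound on the operator norm of the inverse for $0/1$ matrices, and our treatment of very sparse vectors uses their ideas. The operator norm would not give the exponent $2/3$, so we prove the Hilbert--Schmidt estimate in full.

By \cite[Corollary 3.12]{BvH}, a symmetric $m\times m$ matrix with independent symmetric entries bounded by $2$, whose variances sum to at most $\sigma^2$ in each row, has norm at most $3\sigma+r$ with probability at least $1-me^{-cr^2}$. Applied to the symmetric dilation of $S$, this shows that with probability $1-o(1)$,
\begin{equation}\label{eq:Snorm}
\|S\|\le C\sqrt\Lambda .
\end{equation}

\begin{Lemma}\label{lem:peel}
Let $m=\lceil n/\Lambda^{5/4}\rceil$. With probability $1-o(1)$, either $S$ has a zero column, or $\|x\|_2\le n^{o(1)}\|Sx\|_2$ for every $x\in\Sigma_m$.
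\end{Lemma}

\pf Let $J$ be a set of columns. Call a nonzero entry in these columns \emph{private} (relative to $J$) if it is the only such entry in its row, and let $b(J)$ count the nonzero entries in these columns that are not private.

If $|J|=\ell\le m$, then $b(J)$ is a sum of $n$ independent copies of $Y\IND_{\{Y\ge2\}}$, where $Y$ is binomial with parameters $\ell$ and $p$. Put $a=(n/\ell)^{1/20}$. Since $a\ell p\le1$,
$$
\E a^{b(J)}\le\big(1+(a\ell p)^2\big)^n\le\exp\big(\ell\Lambda^2(\ell/n)^{9/10}\big)\le\exp(2\ell\Lambda^{7/8}).
$$
For large $n$ it follows that $\binom n\ell P\big(b(J)>\ell\Lambda^{9/10}\big)\le\exp(-\ell\Lambda^{9/10})$. Hence, with probability $1-o(1)$,
\begin{equation}\label{eq:expand}
b(J)\le\Lambda^{9/10}|J|\qquad\text{whenever }|J|\le m .
\end{equation}

Put $\Delta=\Lambda/\log^2\Lambda$ and $\Phi=(e\Lambda/\Delta)^\Delta$, so that $\log\Phi=O(\Lambda\log\log\Lambda/\log^2\Lambda)$. Call a column \emph{light} if it has at most $\Delta$ nonzero entries, and \emph{heavy} otherwise. By Chernoff's inequality, a column has at most $\Delta$ nonzero entries outside two prescribed rows with probability at most $2\Phi/n$.

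Consider the bipartite graph of the nonzero entries. The expected number of paths of length $2$ or $4$ that join two light columns is at most $(n^3p^2+n^5p^4)(2\Phi/n)^2=o(1)$. So with probability $1-o(1)$ there is no such path, and there are at most $\Lambda\Phi$ light columns. Assume that these events hold, together with \eqref{eq:Snorm} and \eqref{eq:expand}, and that no column is zero.

Let $|J|\le m$. By \eqref{eq:expand}, the number of heavy columns of $J$ with fewer than $\Delta/2$ private entries is at most $2\Lambda^{9/10}|J|/\Delta\le\Lambda^{-1/20}|J|$. A light column of $J$ with no private entry shares a row with a heavy column of $J$, and distinct light columns give distinct heavy ones. Hence there are at most $|J|/2$ such light columns.

Given $x\in\Sigma_m$, let $J_0$ be its support, and define $J_0\supset J_1\supset\cdots$ as follows, with private entries taken relative to $J_r$.
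\begin{itemize}
\item If $|J_r|\ge\Lambda^2\Phi$, remove the columns with at least $g_r=\Delta/2$ private entries. Then $|J_{r+1}|\le2\Lambda^{-1/20}|J_r|$, so there are $O(\Lambda/\log\Lambda)$ such steps.
\item Otherwise, remove the columns with at least $g_r=1$ private entry. Then $|J_{r+1}|\le2|J_r|/3$, so the set is empty after $O(\log\Phi)$ such steps.
\end{itemize}
Let $y_r$ be the restriction of $x$ to $J_0\setminus J_r$. Looking at the rows of the private entries,
$$
\sqrt{g_r}\,\|y_{r+1}-y_r\|_2\le\|S(x-y_r)\|_2\le\|Sx\|_2+C\sqrt\Lambda\,\|y_r\|_2 .
$$
Thus each step multiplies $\|Sx\|_2+\|y_r\|_2$ by at most $C\sqrt{\Lambda/g_r}$. The process starts at $y_0=0$ and ends at $x$, and the product of the factors is at most
$$
(C\log\Lambda)^{O(\Lambda/\log\Lambda)}(C\sqrt\Lambda)^{O(\log\Phi)}
=\exp\Big(O\Big(\frac{\Lambda\log\log\Lambda}{\log\Lambda}\Big)\Big)=n^{o(1)} .
$$
\epf

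To reach supports of proportional size we use the uniform small-ball estimate of \cite[Lemma 2.3]{LM}, which reads as follows. Let $X_1,\dots,X_n$ be independent copies of $X$, and let $\cF$ be a class of functions with $P(|f(X)|>u)\ge\beta$ for all $f\in\cF$. Suppose that the sets $\{|f|>u\}$ have VC dimension at most $c\beta^2n$. Then with probability at least $1-\exp(-c\beta^2n)$, every $f\in\cF$ satisfies $|f(X_i)|>u$ for at least $\beta n/2$ indices $i$.

\begin{Lemma}\label{lem:nogaps}
There are an absolute constant $0<c_1<1$ and a sequence $K=n^{o(1)}$ such that the following holds for $s=\lceil c_1n\rceil$. With probability $1-o(1)$, either $S$ has a zero column, or
\begin{equation}\label{eq:nogaps}
\|x\|_2\le K\big(\|Sx\|_2+\sqrt n\,x_s^*\big)\qquad\text{for every }x\in\R^n .
\end{equation}
\end{Lemma}

\pf Suppose that \eqref{eq:Snorm} holds and that $\|y\|_2\le n^{o(1)}\|Sy\|_2$ on $\Sigma_\ell$. Apply this to the $\ell$ largest coordinates of an arbitrary $x$. The rest of $x$ has norm at most $\sqrt n\,x_\ell^*$, so
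\begin{equation}\label{eq:extend}
\|x\|_2\le n^{o(1)}\big(\|Sx\|_2+\sqrt n\,x_\ell^*\big).
\end{equation}

Let $\ell p\le2$ and $x_\ell^*=1$. With probability at least $\ell p/3$, a row $X$ of $S$ has a nonzero entry at one of the $\ell$ largest coordinates of $x$. By the symmetry of that entry, $P(|\inr{X,x}|>1/2)\ge\ell p/6$. When $x$ is supported in a fixed set of size $\ell'$, the sets $\{|\inr{\cdot,x}|>1/2\}$ have VC dimension $O(\ell')$. Assume that $\ell'\log(en/\ell')\le c(\ell p)^2n$. The quoted lemma and a union bound over supports show that with probability at least $1-\exp(-c(\ell p)^2n)$,
$$
\|Sx\|_2\ge c\sqrt{\ell p}\,\sqrt n\,x_\ell^*\qquad\text{for every }x\in\Sigma_{\ell'} .
$$

This applies to $(\ell,\ell')=(m,\lceil n/\Lambda\rceil)$ and, if $c_1$ is small enough, to $(\lceil n/\Lambda\rceil,s)$. In both cases $\ell p\ge\Lambda^{-1/4}$. Combining it twice with \eqref{eq:extend} extends the conclusion of Lemma~\ref{lem:peel} from $\Sigma_m$ to $\Sigma_s$. One more application of \eqref{eq:extend} gives \eqref{eq:nogaps}.
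\epf

\noindent{\bf Proof of Theorem~\ref{thm:sparse}.} By Harris' inequality, $S$ has no zero row and no zero column with probability at least $(1-1/n)^{2n}$. Hence the event $\cG$ that \eqref{eq:nogaps} holds for both $S$ and $S^\top$ has probability at least $e^{-2}-o(1)$.

Let $d_i$ be the distance from the $i$-th row $X_i$ to the span of the other rows. Let $\nu_i$ be a unit vector orthogonal to the other rows, chosen as a function of them. Then $d_i\ge|\inr{X_i,\nu_i}|=\|S\nu_i\|_2$. Put $\rho=1/(2K\sqrt n)$. On $\cG$, if $d_i\le\rho/\Lambda$ then \eqref{eq:nogaps} forces $(\nu_i)_s^*\ge\rho$.

Given such a vector $\nu_i$, the row $X_i$ has a nonzero entry at one of its $s$ largest coordinates, except with probability $(1-p)^s\le n^{-c_1}$. Conditionally on any such support, $\inr{X_i,\nu_i}$ has a density bounded by $1/(2\rho)$. Therefore
$$
P\big(\cG\cap\{d_i\le\rho/\Lambda\}\big)\le n^{-c_1}+1/\Lambda .
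$$
By Markov's inequality, with probability at least $e^{-2}-o(1)>1/10$, the event $\cG$ holds and the set $I=\{i:d_i\le\rho/\Lambda\}$ has at most $s/2$ elements. On this event $(x_s^*)^2\le(2/s)\sum_{i\notin I}x_i^2$ for every $x$, so
$$
\|x\|_2^2\le CK^2\Big(\|S^\top x\|_2^2+\sum_{i\notin I}x_i^2\Big).
$$
A vector in the kernel of $S^\top$ is supported in $I$, and therefore vanishes. Thus $S$ is invertible. Apply the last inequality to each row of $S^{-1}$ and sum. Since $\|S^{-1}e_i\|_2=1/d_i$,
$$
\|S^{-1}\|_{\HS}^2\le CK^2\Big(n+\sum_{i\notin I}d_i^{-2}\Big)\le CK^2\big(n+n\Lambda^2/\rho^2\big)=n^{2+o(1)} .
$$
\epf

\noindent{\bf Proof of Theorem C.} Let $H_n=n^{1+o(1)}$ be the bound in Theorem~\ref{thm:sparse}. We first work in a single dimension. Let $y$ be a symmetric variable, independent of $(\eta,w)$, with $|y|\le\log n$ and $P(y=0)\ge1/4$. Let
\begin{equation}\label{eq:R}
R\ge H_n\sqrt n\log^2n .
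\end{equation}
Write the $(n+1)\times(n+1)$ matrix generated by $y+R\eta w$ as $Y+R\tilde S$.

Let $\cE_{ij}$ be the event that the $i$-th row and the $j$-th column of $\tilde S$ vanish, and that the complementary submatrix has an inverse of Hilbert--Schmidt norm at most $H_n$. These $(n+1)^2$ events are disjoint, and each has probability at least $(1-p)^{2n+1}/10\ge c/n^2$. Condition on $\tilde S$ in one of them, and apply Lemma~\ref{lem:border} with $h=H_n/R$ and $b=\log n$. Since $y_{ij}=0$ with probability at least $1/4$, for large $n$,
\begin{equation}\label{eq:onescale}
P\Big(\smin(Y+R\tilde S)\le\frac{4H_n\log^2n}R\Big)\ge c,
\end{equation}
where $c$ is an absolute constant.

To obtain a law that does not depend on the dimension, set
$$
\xi=y_0+\sum_{l\ge1}R_l\eta_lw_l ,
$$
with all the variables independent. Here $y_0$ takes the values $0,1,-1$ with probabilities $1/2,1/4,1/4$, the $w_l$ are copies of $w$, and $\eta_l$ is $\{0,1\}$-valued with mean $q_l=(\log n_l)/n_l$. The number $R_l$ is a function of $n_l$, specified below. Choose $n_l$ increasing so fast that $\log n_l\ge2^l$ and
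$$
\sum_lq_l\le\frac12,\qquad1+2\sum_{j<l}R_j\le\log n_l,\qquad n_l^2\sum_{j>l}q_j\to0 .
$$
The series has finitely many nonzero terms almost surely, and $\xi$ is symmetric and non-constant.

In dimension $n_l+1$, the terms with $j>l$ vanish in every entry with probability $1-o(1)$. The variable $y=y_0+\sum_{j<l}R_j\eta_jw_j$ satisfies the assumptions above. So \eqref{eq:onescale} holds for $A_{n_l+1}$, up to an error $o(1)$, whenever $R_l$ satisfies \eqref{eq:R}.

For the first assertion take $R_l=(n_l/\log^2n_l)^{1/\alpha}$. Since $\alpha<2/3$, \eqref{eq:R} holds for large $l$, and the bound in \eqref{eq:onescale} is $n_l^{1-1/\alpha+o(1)}$. Moreover,
$$
\E|\xi|^\alpha\le1+2\sum_lq_lR_l^\alpha=1+2\sum_l\frac1{\log n_l}<\infty .
$$
For the second, take $R_l$ so large that \eqref{eq:R} holds and the bound in \eqref{eq:onescale} is at most $t_{n_l+1}$.
\epf

\section{Results in the smoothed analysis setup}\label{sec:smooth}

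In smoothed analysis one is given an arbitrary matrix $M$, and asks whether random noise makes it well invertible. Sankar, Spielman and Teng \cite{SST} showed that for a standard Gaussian matrix $Z$,
\begin{equation}\label{eq:SST}
P\big(\smin(M+Z)\le t\big)\le Ct\sqrt n\qquad\text{for every }M\text{ and every }t>0,
\end{equation}
and they raised the problem of extending their analysis to other distributions.

For discrete noise no shift-independent estimate is possible \cite{TV,JSS}. For independent entries with bounded densities, \eqref{eq:SST} is known with $n$ in place of $\sqrt n$ (see \cite{TikShift}). Tikhomirov \cite{TikShift} proved \eqref{eq:SST} for independent rows whose three-dimensional marginals have densities bounded by $C/\max\{1,\|x\|_2^{2000}\}$. For centred entries with bounded densities and variance one, he proved it when $M=0$. The next theorem identifies the critical moment for independent entries with bounded densities.

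\medskip
\noindent{\bf Theorem D.} \textit{\begin{enumerate}
\item Let $\alpha>1$. If the entries of $Z$ are independent, have densities bounded by $D$ and satisfy $\E|z_{ij}|^\alpha\le\kappa$, then \eqref{eq:SST} holds with a constant that depends only on $\alpha$, $\kappa$ and $D$.
\item Let $0<\alpha<1$. For every large $n$ there are a variable $z$, with density at most $1$ and $\E|z|^\alpha\le2$, and a multiple $M$ of the identity, such that the matrix $Z$ generated by $z$ satisfies
$$
P\big(\smin(M+Z)\le n^{-1}+9n^{1/2-1/\alpha}\big)\ge c
$$
for an absolute constant $c>0$. In particular, the first assertion is false for every $\alpha<1$.
\end{enumerate}}

\noindent{\bf Proof of Theorem D.} For the first part we may assume that $\alpha\le2$. The small-ball condition holds with $u=1/(4D)$ and $\beta=1/2$, and we use the notation of Section~\ref{sec:AB} for $A=M+Z$. For bounded $n$ the claim follows from (F2), because $\smin(A)\le t$ implies that $d_i\le t\sqrt n$ for some $i$.

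Let $n$ be large, and put $L=\lceil\log^2n\rceil$, $k=L^2$ and $\eps=L^3t$. Theorem B gives \eqref{eq:reduction} with $\omega_L=0$. It therefore suffices to prove that $\sum_iP(\cP_i)\le Ct\sqrt n$, where $\cP_i$ is defined in \eqref{eq:Pi}.

By (F2) and Lemma~\ref{lem:normal}, $P(\cP_i\setminus\cN_{i,L})\le C\eps e^{-L}$. Now fix $B_i$ for which $\cN_{i,L}$ holds and $\nu=\nu_i$ has a coordinate $j$ with $|\nu(j)|=\|\nu\|_\infty\ge L^{-3}$. Write $X=X_i$. Let $Q(x)=1+\lambda\|Tx\|_2^2$ be the function from Lemma~\ref{lem:weights}, and put $\pi_i=\E[p_{i,k}\,|\,B_i]\le1$. On $\cP_i$ one has $Q(X)\le L^6$. By Lemma~\ref{lem:weights} and the definition of $\cN_{i,L}$,
\begin{equation}\label{eq:taulambda}
1\ge\tau:=\|\nu\|_{[L]}\ge2\theta L^{-3}\sqrt\lambda>0 .
\end{equation}

Let $\tilde X$ be obtained from $X$ by replacing $z_{ij}$ with an independent copy $\tilde z$. Then $\tilde X$ has the law of $X$ and is independent of $z_{ij}$. Put $v=\nu-\nu(j)e_j$, so that $\|v\|_{[L-1]}=\tau$ and
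$$
\inr{X,\nu}=\inr{\tilde X,v}+\nu(j)(m_{ij}+z_{ij}).
$$
Set $s=\sqrt\lambda\,|z_{ij}|$. The function $\sqrt Q$ is $\sqrt\lambda$-Lipschitz, and $\sqrt\lambda\le CL^3$ by \eqref{eq:taulambda}. Hence $Q(X)\le L^6$ and $|\tilde z|\le r_0$ together imply $Q(\tilde X)\le C_1L^6\max\{1,s^2\}$. Since $P(|\tilde z|\le r_0)\ge1/2$,
$$
P(\cP_i\,|\,B_i)\le2P\Big(Q(\tilde X)\le C_1L^6\max\{1,s^2\},\ \ |\inr{X,\nu}|\le\eps\ \Big|\ B_i\Big).
$$

We split the last event according to the size of $s$. For the part with $s\le1$, condition on $\tilde X$ and use the density of $z_{ij}$. By Markov's inequality for $1/Q(\tilde X)$, this part has probability at most $C\eps L^3\cdot L^6\pi_i$.

For the part with $s>1$, condition on $z_{ij}$. The conditional probability is at most $C\eps/\tau$ by (F2). It is also at most $C(\eps/\tau)(L^6s^2\pi_i+e^{-cL})$, by Lemma~\ref{lem:key} applied to $\tilde X$ and $v$, with $L-1$ in place of $L$ and $q=(C_1L^6s^2)^{-1}$. Since $\min\{1,x\}\le x^{\alpha/2}$ and $s>1$, it is at most
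$$
C\frac\eps\tau\,s^\alpha\big(L^6\pi_i^{\alpha/2}+e^{-cL}\big).
$$
By \eqref{eq:taulambda} and because $1<\alpha\le2$,
$$
\frac{\E s^\alpha}\tau\le\frac{\kappa\lambda^{\alpha/2}}\tau\le CL^3\lambda^{(\alpha-1)/2}\le CL^6 .
$$

Collecting the estimates, $P(\cP_i)\le C\eps L^{12}\big(\E\pi_i^{\alpha/2}+e^{-cL}\big)$. Since $\sum_i\E\pi_i=k$, concavity gives $\sum_i\E\pi_i^{\alpha/2}\le n(k/n)^{\alpha/2}$. Therefore
$$
\sum_iP(\cP_i)\le CtL^{15}\big(L^2n^{1-\alpha/2}+ne^{-cL}\big)\le Ct\sqrt n ,
$$
where the last step uses $\alpha>1$. This proves the first part.

For the second part, let $R=n^{1/\alpha}$ and $q=1/(10n)$. Let $g$ be uniform on $[-1,1]$, and let $\eta$ be an independent $\{0,1\}$-valued variable with mean $q$. Set
$$
z=(1-\eta)g+\eta(R+g/n),\qquad M=-RI .
$$
The density of $z$ is at most $1/2+qn/2\le1$, and $\E|z|^\alpha\le1+qR^\alpha\le2$. With $S=(\eta_{ij})$ we have $M+Z=R(S-I)+Y$. Given $S$, the entries of $Y$ are independent, symmetric and bounded by $1$, and $|y_{ij}|\le1/n$ when $\eta_{ij}=1$.

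Delete the $i$-th row and column of $S$, and view the result $S'$ as a directed graph. The expected number of cycles in the underlying undirected multigraph, including loops and double edges, is at most $\sum_{l\ge1}(2nq)^l=1/4$. The expected number of directed paths, including those of length zero, is at most $10n/9$. So with probability at least $1/2$ the graph is a forest with at most $5n$ directed paths. In that case $(I-S')^{-1}=\sum_{l\ge0}(S')^l$ is a $0/1$ matrix with at most $5n$ ones.

Let $\cE_i$ be the event that this happens, that $\eta_{ii}=1$, and that the rest of the $i$-th row and column of $S$ vanishes. The events $\cE_i$ are disjoint, and each has probability at least $q(1-q)^{2n}/2\ge c/n$. Given $S$ in $\cE_i$, apply Lemma~\ref{lem:border} to $F=R(S-I)$, with $b=1$ and $h=\sqrt{5n}/R$. Its hypothesis holds for large $n$ because $\alpha<1$. With conditional probability at least $1/2$,
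$$
\smin(M+Z)\le\frac1n+\frac{4\sqrt{5n}}R\le\frac1n+9n^{1/2-1/\alpha}.
$$
\epf

\begin{Remark}
For $\alpha=1$ the proof of the first part gives \eqref{eq:SST} up to a power of $\log n$. We do not know whether that factor is needed.
\end{Remark}

\end{document}
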